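\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\ze}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Failure of unique continuation in normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a norm on $\bR^4$ with a nonzero harmonic function that
vanishes on an open set. The norm can be strictly convex, of class
$C^{1,\alpha}$ for any given $\alpha<1$, and arbitrarily close to the
Euclidean norm. So unique continuation can fail for a homogeneous
variational equation with constant coefficients. The proof uses a
continuous form of the dumbbell theorem of Cannon, Floyd and Parry.
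\end{abstract}
\keywords{unique continuation, Finsler Laplacian, normed space, calibration}
\subjclass[2020]{Primary 35B60; Secondary 31E05, 35J62}
\maketitle

\section{Introduction}\label{sec:intro}

Let $N$ be a norm on $\bR^n$. A function $u\in W^{1,2}_{\rm loc}(\Omega)$
is \emph{$N$-harmonic} if no compactly supported perturbation lowers its
energy $\int N(\nabla u)^2$. These are the harmonic functions, in the
sense of analysis on metric spaces \cite{BB}, of $\bR^n$ with Lebesgue
measure and the distance given by the dual norm $N^*$. When $N$ is
differentiable, they are the weak solutions of the \emph{Finsler Laplace
equation}
\begin{equation}\label{eq:finsler}
\dv\big(N(\nabla u)\,DN(\nabla u)\big)=0.
\end{equation}
The norm has the \emph{unique continuation property} if an $N$-harmonic
function on a connected open set is zero as soon as it vanishes on a
nonempty open subset.

The Euclidean norm has this property because its harmonic functions are
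analytic. For other norms Harnack's inequality and the strong maximum
principle still hold, but the linear theory of unique continuation does
not apply. The linearization of a homogeneous nonlinear equation has no
limit as $\nabla u\to0$, and this is exactly where the question is
decided. The same obstacle occurs in the long-standing problem for the
$p$-Laplacian in dimensions $n\ge3$ (see \cite[Problem 1.1]{Al},
\cite{GM}, and \cite{Me} for recent partial results). It is also why the
theorem of Armstrong and Silvestre \cite{AS} excludes homogeneous
nonlinear operators. Pli\'s \cite{Pl} and Miller \cite{Mi} found linear
counterexamples, and Martio \cite{Ma} found quasilinear ones, but all of
these rely on coefficients that vary from point to point. The question
also arises for spaces with Ricci curvature bounded below, among which
normed spaces are the flat models. There Deng and Zhao \cite{DZ} showed
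that a nonzero harmonic function can vanish to infinite order at a point;
see \cite[Question 4.14]{Vi} for vanishing on an open set. To our
knowledge, no function vanishing on an open set was known to solve a
scalar, homogeneous, coercive variational equation with constant
coefficients without being zero, whatever the exponent.

We construct such a function for equation \eqref{eq:finsler}. The idea
comes from the \emph{dumbbell theorem} of Cannon, Floyd and Parry
\cite{CFP}. They proved that the optimal weight function of a tiled
quadrilateral is exactly constant in the middle of a long bar, whatever
is attached at the ends. The reason is that the weight function is a sum
of cuts which can step up or down at no cost, so that a disturbance is
gone after finitely many columns. We use a bar in the same way, to remove
errors \emph{exactly} within a finite distance. This lets us splice
solutions together without changing the equation.

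To state the result, write points of $\bR^4$ as
$(x,t,s)\in\bR^2\times\bR\times\bR$ and gradients as
$(\zeta,\eta)\in\bR^3\times\bR$. For a norm $H$ on $\bR^3$ and $1\le q<2$,
the \emph{bar norm} is
\[
N_q(\zeta,\eta)=\big(H(\zeta)^q+|\eta|^q\big)^{1/q}.
\]

\medskip\noindent\textbf{Vanishing Theorem.} There are smooth norms $H$
on $\bR^3$, arbitrarily close to the Euclidean norm in $C^\infty(S^2)$,
with the following property. For every $q\in[1,2)$ there is an
$N_q$-harmonic function on $\bR^3\times(-1,1)$ which vanishes for $t\ge0$
and is nonconstant in every neighborhood of every point with $t=0$.
\medskip

For $q>1$ the norm $N_q$ is strictly convex and is $C^{1,q-1}$ away from
the origin. The function then solves $\dv\mathcal A(\nabla u)=0$, where
$\mathcal A$ is continuous, homogeneous and strictly monotone. The
failure passes to every norm that contains $N_q$ as a section, and this
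gives many more examples.

\medskip\noindent\textbf{Corollary.}
\begin{enumerate}
\item For all $n\ge4$ and $\alpha<1$, unique continuation fails for some
strictly convex $C^{1,\alpha}$ norms on $\bR^n$ arbitrarily close to the
Euclidean norm.
\item For all large $n$ and all $q\in[1,2)$, it fails for the norm
\[
\Big(\big(|\zeta_1|^3+\dots+|\zeta_{n-1}|^3\big)^{q/3}+|\zeta_n|^q\Big)^{1/q}.
\]
\item Given $\delta>0$, if $n$ is large, then every norm on $\bR^n$ is
within a factor $1+\delta$ of a norm for which it fails.
\end{enumerate}
\medskip

The proof runs as follows. We choose $H$ so that, among decaying waves in
three directions of the plane, each is overtaken by the next even when
the next has a slightly higher frequency. This gives an $H$-harmonic
function that passes from one wave at $t=-\infty$ to a rotated wave of
higher frequency at $t=+\infty$. We cut off its two tails and stack
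infinitely many rescaled copies in a slab of finite thickness, as in the
examples of Pli\'s and Miller. They would now absorb the cutoff errors in
the coefficients. We have no coefficients, and the errors are absorbed by
the bar $-1<s<1$ instead.

Section~\ref{sec:examples} illustrates the mechanism.
Section~\ref{sec:rates} constructs $H$ by an explicit computation, and
Section~\ref{sec:transfer} constructs the transition between two waves.
Theorem~\ref{thm:bar}, our counterpart of the dumbbell theorem, is
independent of these two sections. A reader who accepts
Theorems~\ref{thm:transition} and \ref{thm:bar} can go directly to
Section~\ref{sec:proof}. The corollary is proved in
Section~\ref{sec:corollary}, and Section~\ref{sec:notes} records what
remains open.

\section{Examples}\label{sec:examples}

A \emph{calibration} of $u$ is a vector field $Z\in L^2_{\rm loc}$ with
\[
\dv Z=0,\qquad N^*(Z)=N(\nabla u),\qquad Z\cdot\nabla u=N(\nabla u)^2.
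\]
The last two conditions imply
$\frac12N(\nabla u+\nabla\varphi)^2\ge\frac12N(\nabla u)^2+Z\cdot\nabla\varphi$.
So a function with a calibration is $N$-harmonic.

\begin{ex}\label{ex:plane}
Give the $(t,s)$-plane the norm $N(\tau,\eta)=|\tau|+|\eta|$. Suppose that
$V(t)$ satisfies $h|V''|\le|V'|$. Then $(V',-sV'')$ is a calibration of
$V$ in the bar $|s|<h$. Its flow lines run along the bar with slope at
most $1$. They are the continuous form of the strictly monotonic skinny
cuts of \cite[Section 4]{CFP}, and their freedom to tilt absorbs the error
$V''$. In particular a harmonic function can be affine on one part of the
bar and not on another. Eriksson-Bique and Sarsa \cite{ES} used the
nonuniqueness of such curves to show that harmonicity is not a local
property.
\end{ex}

\begin{ex}
If $H$ is Euclidean, the same argument shows that $V(x,t)$ is
$N_1$-harmonic for $|s|<1$ whenever $|\Delta V|\le|\nabla V|$. This gives
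no counterexample, since the inequality has the unique continuation
property \cite{Ar}. The trouble is visible in the harmonic function
$e^{-t}\cos x_1+e^{-\mu t}\cos\mu x_2$ with $\mu>1$, in which the lower
frequency takes over as $t$ grows. We need a norm for which the higher
frequency takes over.
\end{ex}

\section{Decay rates}\label{sec:rates}

In this section we find a perturbation of the Euclidean norm that favors
each of three directions over the preceding one.

Let $R$ be the rotation of $\bR^2$ through $120^\circ$. Let $e_0$ be a unit
vector in $\bR^2$, and let $e_j=R^je_0$, with indices modulo $3$. We write
$\zeta=(\xi,\tau)\in\bR^2\times\bR$, regard the $e_j$ as horizontal vectors
of $\bR^3$, and let $\nu=(0,0,1)$. A function $G$ on $\bR^3$ is
\emph{symmetric} if $G(r\zeta)=r^2G(\zeta)$ for all real $r$ and
$G(R\xi,\tau)=G(\xi,\tau)=G(\xi,-\tau)$.

Angle brackets denote the average over
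$\theta=(\theta_0,\theta_1)\in(\bR/2\pi\bZ)^2$. For
$c=(c_0,c_1)\in\bR^2\setminus\{0\}$ set
\[
\zeta(c,\theta)=-\sum_{i=0}^1c_i(\sin\theta_i\,e_i+\cos\theta_i\,\nu).
\]
This is the gradient at $t=0$ of $\sum c_ie^{-t}\cos\theta_i$, where
$\theta_i=e_i\cdot x$. The \emph{rates} of a function $G$ are
\begin{equation}\label{eq:rates}
\alpha_i(c)=\big\langle D^2G(e_i,e_i)\cos^2\theta_i
-D^2G(\nu,\nu)\sin^2\theta_i\big\rangle,\qquad i=0,1,
\end{equation}
where $D^2G$ is evaluated at $\zeta(c,\theta)$. We will see that
$\alpha_i$ is the first order effect of $G$ on the decay rate of the
$i$th wave.

The rates can be computed for the functions
$g_\ell(\zeta)=(\ell\cdot\zeta)^2\log|\ell\cdot\zeta|$. Define
\[
J(X,Y)=\log\max(X,Y)+\min(1,Y/X).
\]
This function is $C^1$ on the closed positive quadrant minus the origin.

\begin{lemma}\label{lemma:ridge}
Let $\ell=(v,w)$, and suppose that $S_i=(v\cdot e_i)^2+w^2$ is positive
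for $i=0,1$. Then the rates of $g_\ell$ are
\[
\alpha_i(c)=\tfrac12(S_i-2w^2)
\big(J(c_i^2S_i,\,c_{1-i}^2S_{1-i})+2-2\log2\big).
\]
\end{lemma}
\begin{proof}
We treat $i=0$. We have
$D^2g_\ell=(\log(\ell\cdot\zeta)^2+3)\,\ell\otimes\ell$. Write
$(v\cdot e_i,w)=\sqrt{S_i}\,(\cos\beta_i,\sin\beta_i)$ and
$\phi_i=\theta_i+\beta_i$. Then
$\ell\cdot\zeta=-\sum c_i\sqrt{S_i}\sin\phi_i$, and
\[
(v\cdot e_0)^2\cos^2\theta_0-w^2\sin^2\theta_0
=(S_0-2w^2)\cos^2\phi_0+S_0\sin2\beta_0\sin\phi_0\cos\phi_0.
\]
The last term contributes nothing to \eqref{eq:rates}, as the substitution
$\phi_0\mapsto\pi-\phi_0$ shows. For $|r|\le1$ the logarithmic potentials
of the arcsine and semicircle laws are
\[
\av{\log|\sin\phi-r|}=-\log2,\qquad
\av{\log|\sin\phi-r|\cos^2\phi}=\tfrac12(r^2-\tfrac12-\log2).
\]
Let $X=c_0^2S_0$ and $Y=c_1^2S_1$. We average first over $\phi_1$ if
$X\le Y$, and first over $\phi_0$ if $X\ge Y$. In both cases
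\[
\av{\log(\ell\cdot\zeta)^2\cos^2\phi_0}=\tfrac12(J(X,Y)-1)-\log2.
\]
Adding $\av{3\cos^2\phi_0}=3/2$ gives the formula.
\end{proof}

\begin{thm}\label{thm:rates}
There is a symmetric function $G$, smooth away from the origin, such that
$\alpha_0(c)-\alpha_1(c)\ge4$ for every $c\ne0$.
\end{thm}
\begin{proof}
Let $\Gamma_{v,w}$ be the sum of the six functions $g_{(R^jv,\pm w)}$. Then
\[
\Gamma_{v,w}(r\zeta)=r^2\Gamma_{v,w}(\zeta)
+r^2\log|r|\,(3|v|^2|\xi|^2+6w^2\tau^2).
\]
Hence $\Gamma_{v',w}-\Gamma_{v,w}$ is symmetric whenever $|v'|=|v|$. Put
$b=w^2$ and $S_j=(v\cdot e_j)^2+b$ for $j=0,1,2$, and assume that all
$S_j$ are positive. By Lemma~\ref{lemma:ridge}, the value of
$\alpha_0-\alpha_1$ for $\Gamma_{v,w}$ is
\[
\Pi(S_0,S_1,S_2)=P(S_0,S_1)+P(S_1,S_2)+P(S_2,S_0),
\]
where
\[
P(S,S')=(S-2b)J(c_0^2S,c_1^2S')-(S'-2b)J(c_1^2S',c_0^2S).
\]
The function $\Pi$ is $C^1$ in $(S_0,S_1,S_2,c)$, and it is unchanged when
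$c$ is scaled.

We next compute $D=(\partial_{S_1}-\partial_{S_2})\Pi$ at a point
$(S_0,S_1,S_2)=(a,1,1)$. Exchanging $c_0$ and $c_1$ turns
$\Pi(S_0,S_1,S_2)$ into $-\Pi(S_0,S_2,S_1)$, so it does not change $D$. We
may therefore take $c_0^2=1$ and $c_1^2=y\in[0,1]$. If $yS'\le S$, then
\[
P_S=\log S+1-\frac{S'}S+\frac{2byS'}{S^2},\qquad
P_{S'}=-\log S+y-1-\frac{2by}S.
\]
If $yS'\ge S$, then
\[
P_S=\log(yS')+1-\frac1y+\frac{2b}{yS'},\qquad
P_{S'}=-\log(yS')+\frac S{S'}-1-\frac{2bS}{yS'^2}.
\]
We substitute these into $D=P_{S'}(a,1)+P_S(1,1)-P_{S'}(1,1)-P_S(1,a)$.
For $a=b=0.45$ the result is
\[
D_1(y)=\begin{cases}
-0.55-\log0.45-0.605\,y,&0\le y\le0.45,\\
-0.1+0.395\,y-\log y-0.405/y,&0.45\le y\le1.
\end{cases}
\]
For $a=4$ and $b=0$ it is
\[
D_2(y)=\begin{cases}
3-\log4,&0\le y\le0.25,\\
1/y-\log y-1-2\log4,&0.25\le y\le1.
\end{cases}
\]

We claim that $E=D_1-D_2/20$ is positive on $[0,1]$. It is decreasing on
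$[0,0.25]$ and concave on $[0.25,0.45]$. On $[0.45,1]$ we have
$y^2E'(y)=0.395y^2-0.95y+0.455$, which changes sign once, from positive to
negative. So the minimum of $E$ is one of
\[
E(0.25)=0.0165\ldots,\qquad E(0.45)=0.0138\ldots,\qquad E(1)=0.0286\ldots,
\]
and the claim holds.

Both derivatives can be realized by rotating $v$. For $D_1$ take
$w^2=0.45$ and $v\perp e_0$ with $(v\cdot e_1)^2=0.55$. For $D_2$ take
$w=0$ and $v=2e_0$. In each case, as $v$ starts to rotate, the velocity of
$(S_0,S_1,S_2)$ is a nonzero multiple of $(0,1,-1)$. The difference
quotients of $\Pi$ converge uniformly for $|c|=1$. Hence some linear
combination $G_0$ of two differences $\Gamma_{v',w}-\Gamma_{v,w}$ is
symmetric and has $\alpha_0-\alpha_1\ge0.01$.

Finally let $G(\zeta)=\int G_0(O\zeta)\varrho(O)\,dO$, where $\varrho$ is a
smooth, conjugation invariant probability density on $SO(3)$ supported
near the identity. Then $G$ is symmetric and is smooth away from the
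origin. We have $g_\ell(O\zeta)=g_{O^T\ell}(\zeta)$, and the rates in
Lemma~\ref{lemma:ridge} are continuous in $(\ell,c)$. So by Fubini's
theorem the rates of $G$ are uniformly close to those of $G_0$ for
$|c|=1$. A positive multiple of $G$ is as required.
\end{proof}

\section{The transfer function}\label{sec:transfer}

In this section we turn Theorem~\ref{thm:rates} into a solution that
passes from one wave to another. We reduce the equation to a map of
$\bR^2$ that advances one unit along the $t$-axis, much as the skinny cut
function of \cite{CFP} advances one column. The reduction is a center
manifold construction of the kind introduced for elliptic equations by
Kirchg\"assner \cite{Ki}.

Let $K$ exceed the $C^{2,1/2}(S^2)$ norm of the function in
Theorem~\ref{thm:rates}. We call $G$ \emph{admissible} if it is symmetric,
$D^2G$ is Lipschitz on $S^2$, $\|G\|_{C^{2,1/2}(S^2)}\le K$, and
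$\alpha_0-\alpha_1\ge3$. Fix such a $G$ and a number $\ze>0$ that is small
in terms of $K$ alone. Set
\[
F(\zeta)=\tfrac12|\zeta|^2+\ze G(\zeta),\qquad H=\sqrt{2F},\qquad \mu=1+\ze.
\]
Then $DG$ is Lipschitz, $F$ is uniformly convex and $H$ is a norm. In this
section a \emph{solution} is a weak solution of
\[
\dv DF(\nabla u)=\Delta u+\ze\dv DG(\nabla u)=0.
\]
We use the standard interior estimates \cite[Chapter 8]{Gi}. Solutions
are locally in $W^{2,2}\cap C^{1,\gamma}$ for some $\gamma>0$, with norms
controlled by the energy on a larger set. Where $|\nabla u|$ is bounded
above and below, Schauder's estimates bound $u$ in $C^{2,\gamma'}$ for
some $\gamma'>0$.

Let $\kappa_0=1$, $\kappa_1=\mu$ and $\theta_i=\kappa_ie_i\cdot x$. We
consider functions that are $2\pi$-periodic in $\theta_0$ and $\theta_1$.
Such a function is \emph{balanced} if it is even in $\theta$ and changes
sign under $\theta\mapsto\theta+(\pi,\pi)$. A vector field is balanced if
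it has the same symmetries as the gradient of a balanced function. If $W$
is balanced, so is $DG(W)$. A balanced function is a series in
$\cos(m\cdot\theta)$ with $m_0+m_1$ odd. The \emph{frequency} of such a
term is $\kappa=|m_0e_0+m_1\mu e_1|$. When $\mu=1$ we have
$\kappa^2=m_0^2-m_0m_1+m_1^2$. It follows that all terms other than
$\cos\theta_0$ and $\cos\theta_1$ have $\kappa\ge3/2$.

For a vector field $W$ and for $c\in\bR^2$, put
\[
\|W\|^2=\int_{\bR}\av{|W|^2}\,e^{2t-|t|/2}\,dt,\qquad
u_c=\sum_{i=0}^1c_ie^{-\kappa_it}\cos\theta_i.
\]
If $\Delta u+\dv W=0$, the \emph{amplitudes} of the pair $(u,W)$ are
\[
c_i(t)=\kappa_i^{-1}\big\langle(\kappa_iu-\partial_tu-W\cdot\nu)
\cos\theta_i\big\rangle.
\]

\begin{lemma}\label{lemma:linear}
Let $W$ be balanced with $\|W\|<\infty$, and let $c\in\bR^2$. There is a
unique balanced $u$ with $\|\nabla u\|<\infty$, $\Delta u+\dv W=0$ and
$c_i(0)=c_i$. It has the form $u=u_c+\mathcal LW$, where $\mathcal L$ is
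linear and
\[
\|\nabla\mathcal LW\|\le C\|W\|,\qquad
\|\nabla\partial_{\theta_i}\mathcal LW\|\le C\|\partial_{\theta_i}W\|
\]
with an absolute constant $C$. The amplitudes are absolutely continuous,
and
\begin{equation}\label{eq:ode}
c_i'=-\kappa_ic_i+\big\langle W\cdot(\sin\theta_i\,e_i-\cos\theta_i\,\nu)\big\rangle.
\end{equation}
\end{lemma}
\begin{proof}
Consider one term $a(t)\cos(m\cdot\theta)$ of $u$, of frequency $\kappa$.
Let $\beta(t)$ be the coefficient of $\cos(m\cdot\theta)$ in $W\cdot\nu$.
Let $\omega(t)$ be the coefficient of $\sin(m\cdot\theta)$ in the
component of $W$ along $\nabla(m\cdot\theta)$. The equation is
$(a'+\beta)'=\kappa^2a-\kappa\omega$. With $y_\pm=a'+\beta\pm\kappa a$ it
becomes
\[
y_+'=\kappa y_+-\kappa(\beta+\omega),\qquad
y_-'=-\kappa y_-+\kappa(\beta-\omega).
\]
For the term $\cos\theta_i$ we have $c_i=-y_-/(2\kappa_i)$, which gives
\eqref{eq:ode}.

We integrate the equation for $y_+$ from $+\infty$. We integrate the
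equation for $y_-$ from $-\infty$ if $\kappa\ge3/2$, and from $0$ if
$\kappa=\kappa_i$. The logarithm of the weight $e^{t-|t|/4}$ has slope
$3/4$ for $t>0$ and slope $5/4$ for $t<0$. So, after conjugation by the
weight, the kernels are bounded by $\kappa e^{-\kappa|t-t'|}$, by
$\kappa e^{-(\kappa-5/4)|t-t'|}$, and by $2e^{-|t-t'|/8}$, respectively.
Young's inequality bounds $y_\pm$ by $\beta$ and $\omega$ in the weighted
norm, uniformly in $m$. Summing over $m$ gives the first estimate, and
summing with the factors $m_i^2$ gives the second. The only balanced
harmonic functions of finite norm are the $u_c$, so $u$ is unique.
\end{proof}

The map $u\mapsto u_c+\ze\mathcal LDG(\nabla u)$ is a contraction for the
norm $\|\nabla u\|$. Let $\Theta(c)$ be its fixed point. This is the unique
balanced solution of finite norm whose amplitudes at $t=0$ are $c$, where
$W=\ze DG(\nabla u)$. The map $\Theta$ is Lipschitz, it satisfies
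$\Theta(rc)=r\Theta(c)$, and
\begin{equation}\label{eq:close}
\|\nabla(\Theta(c)-u_c)\|\le C\ze|c|.
\end{equation}
A translate in $t$ of a solution of finite norm again has finite norm.
Hence, if $c(t)$ denotes the amplitudes of $\Theta(c)$, then
\begin{equation}\label{eq:shift}
\Theta(c)(x,t+t')=\Theta(c(t'))(x,t).
\end{equation}
We define the \emph{transfer function} by $\Phi(c)=c(1)$. It is a
homogeneous bijection of $\bR^2$, and it is Lipschitz by \eqref{eq:ode}.
The next estimate is useful because its error is relative to $c_i$,
however small $c_i/|c|$ is.

\begin{lemma}\label{lemma:transfer}
As $\ze\to0$, uniformly in $c\ne0$ and in admissible $G$,
\[
\Phi(c)_i=c_i\exp\big(-\kappa_i-\ze\alpha_i(c)+o(\ze)\big).
\]
If $c_i=0$, then $\Theta(c)$ does not depend on $\theta_i$.
\end{lemma}
\begin{proof}
We may assume that $|c|=1$. Let $u=\Theta(c)$, $v=\partial_{\theta_i}u$ and
$v_c=\partial_{\theta_i}u_c$. Let $A=D^2G(\nabla u)$, with $A=0$ where
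$\nabla u=0$. Then $\partial_{\theta_i}W=\ze A\nabla v$, and $A$ is bounded
in terms of $K$. The $W^{2,2}$ estimate on unit slabs shows that
$\|\nabla v\|<\infty$. Lemma~\ref{lemma:linear} gives
$\|\nabla(v-v_c)\|\le C\ze\|\nabla v\|$, and therefore
\begin{equation}\label{eq:relative}
\|\nabla(v-v_c)\|\le C\ze|c_i|.
\end{equation}
This proves the last assertion.

Integrating by parts in $\theta_i$ turns \eqref{eq:ode} into
\[
c_i'=-\kappa_ic_i+\ze\big\langle A\nabla v\cdot
(\cos\theta_i\,e_i+\sin\theta_i\,\nu)\big\rangle.
\]
We have
$\nabla v_c=-\kappa_ic_i(0)e^{-\kappa_it}(\cos\theta_i\,e_i-\sin\theta_i\,\nu)$.
Since the matrix $A$ is symmetric, \eqref{eq:relative} gives
\[
e^{\kappa_i}c_i(1)=c_i(0)\Big(1-\ze\kappa_i\int_0^1
\big\langle A(e_i,e_i)\cos^2\theta_i-A(\nu,\nu)\sin^2\theta_i\big\rangle\,dt
+O(\ze^2)\Big).
\]
By \eqref{eq:close}, $\nabla u=e^{-t}\zeta(c,\theta)+O(\ze)$ in $L^2$ on
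the slab $0\le t\le1$. The measure of $\{\theta:|\zeta(c,\theta)|<r\}$
tends to $0$ with $r$, uniformly for $|c|=1$. Also $D^2G$ is homogeneous
of degree $0$ and is H\"older continuous on $S^2$, with bounds depending
only on $K$. Hence $A-D^2G(\zeta(c,\theta))$ tends to $0$ in $L^1$ on the
slab, uniformly in $c$ and $G$. So the integral is $\alpha_i(c)+o(1)$.
\end{proof}

We now describe the two pure waves. Let $M=\Theta(1,0)$. It depends only
on $\theta_0$ and $t$, so its second amplitude is always $0$. By
\eqref{eq:shift} its first amplitude is a continuous multiplicative
function of $t$. Hence
\[
M(x,t)=e^{-\lambda t}M(x,0),
\]
and $\lambda=1+O(\ze)$ by Lemma~\ref{lemma:transfer}. Interpolating
between \eqref{eq:close} and the $C^{1,\gamma}$ estimate shows that $M$ is
$C^1$-close to $e^{-t}\cos\theta_0$ for $|t|\le1$. So $\nabla M$ never
vanishes, and $M$ is $C^2$.

Next let
\[
M^*(x,t)=M(\mu R^{-1}x,\mu t).
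\]
This is a solution because $G$ is symmetric. It is balanced, it depends
only on $\theta_1$ and $t$, and it has finite norm because
$3/4<\mu\lambda<5/4$. Thus $M^*$ is a nonzero multiple of $\Theta(0,1)$.

\begin{thm}\label{thm:transition}
There are a balanced solution $T$ on $\bR^3$ and numbers $b\ne0$ and
$\delta>0$ with the following property. In the $C^2$ norm on the slab
$|t-n|\le1$,
\begin{align*}
T-M&=O(e^{-\lambda n-\delta|n|})&&\text{as }n\to-\infty,\\
T-bM^*&=O(e^{-\mu\lambda n-\delta n})&&\text{as }n\to+\infty.
\end{align*}
\end{thm}
\begin{proof}
From here on constants may depend on $\ze$. Let $c(n)=\Phi^n(1,1)$ for
$n\in\bZ$. By Lemma~\ref{lemma:transfer} both coordinates of $c(n)$ are
positive, and each step increases $\log(c_1/c_0)$ by
\[
-(\mu-1)+\ze(\alpha_0-\alpha_1)+o(\ze)\ge\ze.
\]
So $c_1(n)\le e^{-\ze|n|}c_0(n)$ for $n\le0$, and
$c_0(n)\le e^{-\ze n}c_1(n)$ for $n\ge0$.

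Let $n\le0$. Since $\Phi$ is Lipschitz and
$\Phi(c_0,0)=(e^{-\lambda}c_0,0)$, we have
\[
c_0(n+1)=e^{-\lambda}c_0(n)\big(1+O(e^{-\ze|n|})\big).
\]
The product of these positive factors converges. So there is $a>0$ with
$e^{\lambda n}c(n)=(a,0)+O(e^{-\ze|n|})$. Let $T=\Theta(1,1)/a$. By
\eqref{eq:shift} and the Lipschitz continuity of $\Theta$,
\[
e^{\lambda n}T(x,t+n)-M(x,t)=O(e^{-\ze|n|})
\]
in $W^{1,2}$ on the slab $|t|\le3$. Here we use Poincar\'e's inequality,
which applies because balanced functions have mean zero. Interpolation
with the $C^{1,\gamma}$ estimate shows that the difference tends to $0$ in
$C^1$ for $|t|\le2$. The gradient of the first term is then bounded away
from $0$, so Schauder's estimates apply. A second interpolation gives the
bound in $C^2$, with a smaller exponent $\delta$.

For $n\ge0$ the argument is the same, with the two coordinates exchanged
and with $M^*$ and $\mu\lambda$ in place of $M$ and $\lambda$.
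\end{proof}

\section{Bars}\label{sec:bars}

In this section we show that a bar removes a small error and changes
nothing at a short distance from it. We keep $F$ and $H$, and we fix
$q\in[1,2)$. If $V(x,t)$ solves $\dv DF(\nabla V)=0$, then
$(DF(\nabla V),0)$ is a calibration of $V$ for the norm $N_q$.

For $q=1$ we will argue as in Example~\ref{ex:plane}. For $q>1$ we use a
barrier of the kind familiar from the theory of dead cores \cite{Di}.

\begin{thm}\label{thm:bar}
For every $B\ge1$ there is $c>0$ such that the following holds for all
$h\ge1$. Let $V$ be a $C^2$ function on $\bR^2\times[0,3]$, periodic in $x$
under a lattice, with
\[
B^{-1}\le|\nabla V|\le B,\qquad |D^2V|\le B.
\]
Suppose that $f=\dv DF(\nabla V)$ vanishes unless $1\le t\le2$, and that
\[
|f|\le c\,h^{-q/(2-q)}.
\]
Then there is a function $u$ on $\bR^2\times(0,3)\times(-h,h)$, with the
same periods as $V$ and with a calibration $Z$ for $N_q$, such that:
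\begin{enumerate}
\item $u=V$ and $Z=(DF(\nabla V),0)$ for $t<1/2$ and for $t>5/2$;
\item $|u-V|\le1$;
\item on a period cell, the energy of $u$ is at most that of $V$.
\end{enumerate}
\end{thm}
\begin{proof}
Suppose first that $q=1$. The dual norm is the maximum of $H^*$ and the
absolute value of the last coordinate, and $H^*(DF(\zeta))=H(\zeta)$. For
small $c$ we have $|sf|\le c\le H(\nabla V)$. So we may take $u=V$ and
$Z=(DF(\nabla V),-sf)$.

Now let $q>1$. Then $N_q^2/2$ is $C^1$ and strictly convex, and its
gradient is
\[
\mathcal A(\zeta,\eta)=\big((N_q/H)^{2-q}DF(\zeta),\;
N_q^{2-q}|\eta|^{q-2}\eta\big).
\]
Let $u$ minimize the energy on a period cell among periodic functions that
equal $V$ on $t=0$, on $t=3$ and on $s=\pm h$. Then
$Z=\mathcal A(\nabla u)$ is a calibration, and (3) holds.

In this paragraph we construct a supersolution. Fix a smooth function
$\chi\colon\bR\to[0,1]$ that equals $1$ on $[1,2]$ and is positive exactly
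on $(1/2,5/2)$. Let $r=2/(2-q)>2$. For small $\sigma>0$ put
\[
\varphi(t)=\sigma\chi(t)^r,\qquad w=\varphi(t)\,(3-e^{-s/h}).
\]
Then $0\le w\le3\varphi$. Write $\nabla(V+w)=(\zeta,\eta)$, so that
\[
\zeta=\nabla V+\varphi'(3-e^{-s/h})\nu,\qquad
\eta=\varphi e^{-s/h}/h,\qquad \partial_s\eta=-\eta/h.
\]
For small $\sigma$ we have $(2B)^{-1}\le|\zeta|\le2B$ and $0\le\eta\le1$. In
this range
\[
\mathcal A(\zeta,\eta)=\big(DF(\zeta)+\eta^qE_1(\zeta,\eta^q),\;
\eta^{q-1}E_2(\zeta,\eta^q)\big),
\]
where $E_1$ and $E_2$ are $C^1$ and $E_2$ has a positive lower bound. We
take the divergence where $\varphi>0$. Since $D^2F$ is Lipschitz in this
range, the term $DF(\zeta)$ contributes $f+O(|\varphi'|+|\varphi''|)$. The
term $\eta^qE_1$ contributes $O(\varphi^q+|\varphi'|)$. The last component
contributes $-(q-1)E_2\eta^{q-1}/h+O(\varphi^q+|\varphi'|)$. Therefore
\[
\dv\mathcal A(\nabla(V+w))\le f-c_1h^{-q}\varphi^{q-1}
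+C(|\varphi'|+|\varphi''|+\varphi^q),
\]
where $c_1>0$ and $C$ do not depend on $h$ or $\sigma$. Because
$r-2=r(q-1)$,
\[
|\varphi'|+|\varphi''|+\varphi^q\le C\sigma^{2-q}\varphi^{q-1}.
\]
Choose $\sigma=c_2h^{-q/(2-q)}$ with $c_2$ small. Then
\[
\dv\mathcal A(\nabla(V+w))\le f-\tfrac12c_1h^{-q}\varphi^{q-1}.
\]
On the support of $f$ the subtracted term equals
$\frac12c_1c_2^{q-1}h^{-q/(2-q)}$. So the right side is nonpositive if
$c\le\frac12c_1c_2^{q-1}$. Where $\varphi=0$ the divergence is $f=0$. The
field $\mathcal A(\nabla(V+w))$ is continuous across $t=1/2$ and $t=5/2$.
Thus $V+w$ is a weak supersolution.

Since $w\ge0$, the function $(u-V-w)_+$ has zero boundary values. Testing
with it and using the strict monotonicity of $\mathcal A$, we obtain
$u\le V+w$. The same argument applied to $-V$ gives $u\ge V-w$. So
$|u-V|\le3\varphi$, which implies (1) and (2).
\end{proof}

\section{The proof of the vanishing theorem}\label{sec:proof}

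We prove the conclusion of the theorem for every norm $H$ of
Section~\ref{sec:transfer}. Taking $G$ from Theorem~\ref{thm:rates} and
letting $\ze$ be small gives the smooth norms in the statement. Fix
$q\in[1,2)$, and let $T$, $b$ and $\delta$ be as in
Theorem~\ref{thm:transition}. For large integers $j$ set
\[
k_j=\mu^j,\qquad L_j=\sqrt{k_j}.
\]

We first cut off the tails of $T$. Let $\psi$ be a smooth function with
$\psi=0$ on $(-\infty,0]$ and $\psi=1$ on $[1,\infty)$. Define
\[
T_j=\begin{cases}
M+\psi(L_j+1+t)\,(T-M),&t\le0,\\
bM^*+\psi(L_j+1-t)\,(T-bM^*),&t\ge0.
\end{cases}
\]
Then $T_j$ is a solution except where $L_j\le|t|\le L_j+1$. We call the
two slabs $L_j-1\le|t|\le L_j+2$ the \emph{collars}. Translate a collar to
$0\le t\le3$, and divide $T_j$ by $e^{\lambda(L_j+2)}$ for the left collar
or by $be^{-\mu\lambda(L_j-1)}$ for the right one. By
Theorem~\ref{thm:transition} the result $V$ is within $O(e^{-\delta L_j})$
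of $M$ or of $M^*$ in $C^2$. So it satisfies the bounds of
Theorem~\ref{thm:bar} with $B$ independent of $j$, and
\[
|\dv DF(\nabla V)|\le Ce^{-\delta\sqrt{k_j}}.
\]
For all $j$ at least some $j_0$, this is less than $ck_j^{-q/(2-q)}$.

We apply Theorem~\ref{thm:bar} in both collars with $h=k_j$, undo the
normalization, and keep $T_j$ outside the collars. By part (1) of that
theorem the functions and their calibrations fit together. We obtain a
calibrated function $u_j$ on $\bR^3\times(-k_j,k_j)$ such that
\[
u_j=M\ \text{ for }t\le-L_j-2,\qquad u_j=bM^*\ \text{ for }t\ge L_j+2.
\]
In these two regions its calibration is $(DF(\nabla u_j),0)$.

We next stack rescaled copies. Let $d_j=(L_j+3)/k_j$. The series
$\sum d_j$ converges, so there are numbers $t_j\nearrow0$ with
$t_{j+1}=t_j+d_j+d_{j+1}$. Define
\[
A_{j_0}=1,\qquad A_{j+1}=A_j\,b\,e^{-\lambda k_{j+1}(d_j+d_{j+1})}.
\]
On the $j$th slab $|t-t_j|\le d_j$, and for $|s|<1$, set
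\[
u(x,t,s)=A_j\,u_j\big(k_jR^{-j}x,\;k_j(t-t_j),\;k_js\big).
\]
We use the formula for $j_0$ also to the left of the first slab, and we
set $u=0$ for $t\ge0$. Near the common boundary of slabs $j$ and $j+1$,
both formulas give
\begin{equation}\label{eq:interface}
u=A_{j+1}M\big(k_{j+1}R^{-j-1}x,\;k_{j+1}(t-t_{j+1})\big).
\end{equation}
Dilations, multiplication by constants and the rotation $R$ carry
calibrated functions to calibrated functions. So $u$ has a calibration $Z$
on $t<0$, and $Z=(DF(\nabla u),0)$ near each common boundary. Set $Z=0$ for
$t\ge0$.

It remains to cross the hyperplane $t=0$. Let
$Q_j=|A_j|e^{\lambda(L_j+3)}$. Then
\[
Q_{j+1}=|b|\,e^{-\lambda(1+\mu)(L_j+3)}Q_j,
\]
so $\sum k_jQ_j<\infty$. For $|t|\le L_j+3$ we have
$|T_j|+|\nabla T_j|\le Ce^{\lambda(L_j+3)}$. Part (2) of
Theorem~\ref{thm:bar} shows that $|u|\le CQ_j$ on the $j$th slab. The
period cells of the slabs have bounded diameter. So part (3) shows that,
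for each bounded set, the integral of $|\nabla u|^2$ over its intersection
with the $j$th slab is $O(k_j^2Q_j^2)$. Thus $u\to0$ uniformly as
$t\nearrow0$, and $\nabla u$ is locally square integrable up to $t=0$.
Hence $u\in W^{1,2}_{\rm loc}(\bR^3\times(-1,1))$. Since
$|Z|\le C|\nabla u|$, we also have $Z\in L^2_{\rm loc}$.

Let $\phi$ be a test function on $\bR^3\times(-1,1)$. Then
\[
\int_{t<t_j+d_j}Z\cdot\nabla\phi
=\int_{t=t_j+d_j}\phi\,DF(\nabla u)\cdot\nu=O(k_jQ_j).
\]
Letting $j\to\infty$ shows that $\dv Z=0$ everywhere. So $Z$ is a
calibration, and $u$ is $N_q$-harmonic.

Finally, \eqref{eq:interface} shows that $\nabla u$ vanishes nowhere on the
hyperplanes $t=t_j+d_j$, and these accumulate on $t=0$. The vanishing
theorem follows. \qed

\section{The proof of the corollary}\label{sec:corollary}

All three parts rest on the following lemma.

\begin{lemma}\label{lemma:lift}
Let $N'$ be a norm on $\bR^n$, and let $\iota\colon\bR^4\to\bR^n$ be a
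linear map with $N'\circ\iota=N_q$, where $N_q$ is as in
Section~\ref{sec:proof}. Then $N'$ does not have the unique continuation
property.
\end{lemma}
\begin{proof}
Let $P=\iota^T$, which is surjective, and let $u$ and $Z$ be as in
Section~\ref{sec:proof}. The function $u'=u\circ P$ is defined on a slab,
is not zero, and vanishes on an open set. Its gradient is
$\iota(\nabla u\circ P)$. By the Hahn--Banach theorem, each $z\in\bR^4$ has
a preimage under $P$ with the same dual norm. Let $e(z)$ be the one of
least Euclidean length; this is a Borel function of $z$. The field
$Z'=e\circ Z\circ P$ satisfies the two pointwise conditions for a
calibration of $u'$. It is constant along $\ker P$ and it projects to $Z$,
so it is divergence free.
\end{proof}

For part (1) of the corollary, take $q$ close to $2$ and $\ze$ small, and
apply Lemma~\ref{lemma:lift} to the norm $(N_q^2+|\cdot|^2)^{1/2}$ on
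$\bR^4\times\bR^{n-4}$.

For part (2), let $G$ be as in Theorem~\ref{thm:rates}. By the Funk--Hecke
formula, the operator
\[
m\longmapsto\int_{S^2}|\ell\cdot\zeta|^3\,m(\ell)\,d\ell
\]
multiplies the spherical harmonics of degree $2k$ by
\[
4\pi\,\frac{3\cdot1\cdot(-1)\cdots(5-2k)}{4\cdot6\cdots(2k+4)}.
\]
These numbers are nonzero and have order $k^{-9/2}$. So the operator is an
isomorphism of the space of smooth even functions on $S^2$. As
$\ze\to0$, $H^3$ tends to $1$ in $C^\infty(S^2)$. Thus for a fixed small
$\ze$ it is the image of a positive function $m$.

We approximate this integral by Riemann sums, averaged over the finite
group generated by $R$ and $\tau\mapsto-\tau$. The sums converge uniformly
and are bounded in $C^{2,1}(S^2)$, so they converge in $C^{2,1/2}(S^2)$.
Hence there are vectors $\ell_i$ such that the norm
$H'(\zeta)=(\sum|\ell_i\cdot\zeta|^3)^{1/3}$ satisfies
$\frac12H'^2=\frac12|\zeta|^2+\ze G'$ with $G'$ admissible.
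Section~\ref{sec:proof} applies to $H'$ for every $q\in[1,2)$. Now use
Lemma~\ref{lemma:lift} with $\iota(\zeta,\eta)=((\ell_i\cdot\zeta)_i,\eta)$,
adding zero vectors $\ell_i$ to reach any larger dimension.

For part (3), let $N_0$ be a norm on $\bR^n$. Dvoretzky's theorem \cite{Dv}
says that $N_0$ has a four-dimensional section that is within a factor
$1+o(1)$ of a Euclidean norm as $n\to\infty$, uniformly in $N_0$. So for
large $n$, for $q$ near $2$ and for small $\ze$, there is an injective
linear map $\iota$ with
$N_0\circ\iota\le N_q\le(1+\delta)N_0\circ\iota$. The norm
\[
N'(z)=\inf_{z'\in\bR^4}\big(N_q(z')+(1+\delta)N_0(z-\iota z')\big)
\]
satisfies $N_0\le N'\le(1+\delta)N_0$ and $N'\circ\iota=N_q$.
Lemma~\ref{lemma:lift} completes the proof of the corollary. \qed

\section{Notes}\label{sec:notes}

We close with some remarks on the scope of the result.

For $q=1$ the function constructed in Section~\ref{sec:proof} is $C^1$ and
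does not depend on $s$. Only its calibration uses the bar.

There is no such example for a differentiable norm in the plane. There a
harmonic function and the stream function of its calibration form a
quasiregular map, and a nonconstant quasiregular map is open and discrete
\cite{AIM}. We do not know what happens for norms on $\bR^3$.

The norms $N_q$ are not $C^{1,1}$ along $\eta=0$, and
Theorem~\ref{thm:bar} depends on this. So we do not decide unique
continuation for smooth uniformly convex norms. For the same reason the
method does not reach the Euclidean $p$-Laplacian.

Section~\ref{sec:transfer} needs two derivatives of $H$, so it does not
cover polyhedral norms. It would be interesting to know whether unique
continuation fails in high dimensions for the energy
$\int\max_i|\partial_iu|^2$, which is the direct analogue of the energy
behind squared rectangles.

\end{document}
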